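\documentclass[a4paper,11pt,reqno]{amsart}
\numberwithin{equation}{section}
\usepackage{amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\s}{\mathbb{S}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\pa}{\partial}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sgn}{sgn}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\title{Steady water waves in the limit of vanishing viscosity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study which steady periodic gravity waves of the Euler equations are limits of Navier--Stokes waves, driven by a weak wind over a no-slip bed, as the viscosity tends to zero. Every limit without stagnation on the boundary has constant vorticity. Conversely, every such wave of constant vorticity whose bed carries a non-degenerate Prandtl layer is a limit. The amplitude is arbitrary, and critical layers and overhanging profiles are allowed. The proof uses the stream function of the viscous flow as a coordinate near the boundary, which makes the inverse function theorem applicable uniformly in the viscosity.
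\end{abstract}

\maketitle

\section{Introduction}\label{sec:introduction}

The theory of steady rotational water waves, from Dubreil-Jacotin \cite{DJ} to Constantin and Strauss \cite{CS}, contains an arbitrary function: the Euler equations do not say how the vorticity varies from one streamline to the next. This freedom has produced a great variety of waves. Constant vorticity gives critical layers \cite{Wahlen,CSV} and overhanging profiles \cite{HW,DPMW,CH}. Affine vorticity gives many critical layers \cite{EEW} and the trimodal waves of Ehrnstr\"om and Wahl\'en \cite{EW}. Other choices give any number of modes \cite{KL} and waves without symmetry \cite{WYZ}. See \cite{survey} for a survey.

In a viscous fluid there is no such freedom, since in a steady state even the smallest viscosity has had time to redistribute the vorticity. This raises a basic question. Which steady waves of the Euler equations are limits of steady waves of the Navier--Stokes equations?

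We consider periodic waves over a horizontal no-slip bed. The energy lost to friction is supplied by a wind, which acts on the surface and vanishes with the viscosity $\nu$. The answer has three parts.
\begin{itemize}
\item A limit without stagnation on the boundary has \emph{constant vorticity} throughout the fluid, critical layers included (Theorem~\ref{thm:selection}(i)). The multimodal waves of \cite{EEW,EW} are not limits.
\item The constant is tied to the shear stress of the wind by an explicit formula (Theorem~\ref{thm:selection}(ii)). For an irrotational wave this stress cannot be zero.
\item \emph{Every} wave of constant vorticity without stagnation on the boundary is a limit, provided that its bed carries a non-degenerate Prandtl layer (Theorem~\ref{thm:main}). No smallness, symmetry or monotonicity is assumed. The wave may overhang and may have interior stagnation points.
\end{itemize}
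The last statement is the main result. Its hypothesis concerns only the velocity along the bed, and we verify it on global bifurcation curves. For example, in moderately deep water it holds for all but a discrete set of Stokes waves on the whole curve. These waves are sustained by a constant shear stress and by a pressure proportional to the sine of the surface inclination, as in Jeffreys' sheltering law \cite{Jeffreys}.

Some comments on earlier work. That weak viscosity makes the vorticity constant inside closed streamlines is the principle of Prandtl and Batchelor \cite{Batchelor}, and the constant is found by matching with a periodic boundary layer \cite{Wood}. For water waves, Longuet-Higgins \cite{LH53} discovered by a formal small-amplitude expansion that the surface layer leaves behind a vorticity which does not vanish with $\nu$. Formal and numerical treatments of steeper waves are given in \cite{LH92,FM}. Theorem~\ref{thm:selection} is a rigorous form of these ideas.

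On the side of existence, Fei, Gao, Lin and Tao \cite{FGLT} constructed Prandtl--Batchelor flows close to a rigid rotation in a disk. Drivas, Iyer and Nguyen \cite{DIN} constructed periodic Prandtl layers for a small velocity mismatch, and Guo and Nguyen \cite{GN} justified the Prandtl expansion over a short moving plate. For free surfaces, Leoni and Tice \cite{LT} obtained small forced travelling waves at fixed viscosity, and Masmoudi and Rousset \cite{MR} proved the inviscid limit for the initial-value problem on a finite time interval. To our knowledge, the inviscid limit of steady waves over a no-slip bed has not been established before, even at small amplitude.

The main difficulty is that the mean vorticity on a streamline is restored only at the rate $\nu$, while the nonlinear terms are of order one. We use von Mises' change of variables for the Navier--Stokes flow itself. Advection then becomes linear, and every nonlinear term in the vorticity equation carries a factor $\nu$. Critical layers obstruct this change of variables only in the interior, where the vorticity is constant up to an exponentially small error.

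We do not treat stagnation on the boundary, separation of the layer at the bed, solitary waves or stability. The strength of the wind, like the wave speed, is an unknown of the problem.

The paper is organised as follows. Section~\ref{sec:formulation} contains the equations and the change of variables, and Section~\ref{sec:functional} the function spaces. In Section~\ref{sec:linear} we invert the linearised operator uniformly in $\nu$, and in Section~\ref{sec:existence} we construct the viscous waves. Section~\ref{sec:structure} contains the necessary conditions, the existence of Prandtl layers and examples.

\section{Mathematical formulation}\label{sec:formulation}

Let $\s:=\R/2\pi\Z$. The fluid occupies the domain $\Omega\subset\s\times\R$ between the bed $B=\{y=0\}$ and a simple closed curve $S$ above it which winds once around the cylinder. On $S$ we use the arclength $s$, with the fluid on the right, the outward normal $n=(-y_s,x_s)$, and the curvature $\kappa$, where $(x_{ss},y_{ss})=\kappa n$. In the frame of the wave the velocity is $\mathbf u=(\psi_y,-\psi_x)$. We write $\omega:=\Delta\psi$, and $V:=\pa_n\psi$ on $S$. Let $H$ be the sum of the pressure and $\frac12|\mathbf u|^2+gy$, and put
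\[
\Theta(w):=w\,d\psi+\nu\,(w_y\,dx-w_x\,dy),\qquad \delta:=\sqrt\nu .
\]
A \emph{viscous wave} is a classical solution, with $\psi$ and $H$ periodic, of
\begin{subequations}\label{eq:NS}
\begin{align}
dH&=\Theta(\omega) &&\text{in }\Omega,\label{eq:NSa}\\
\psi=0,\qquad \psi_y&=c &&\text{on }B,\\
\psi=m,\qquad \omega+2\kappa V&=\sigma &&\text{on }S,\label{eq:NSc}\\
\tfrac12V^2+gy+\Pi-2\nu V_s&=H &&\text{on }S.
\end{align}
\end{subequations}
The first line is the steady Navier--Stokes system. The second is the no-slip condition for a wave travelling with velocity $-c$. The last two say that $S$ is a streamline on which the air exerts the constant shear stress $\nu\sigma$ and the pressure $\Pi$. Note that
\begin{equation}\label{eq:dTheta}
d\Theta(w)=(\mathbf u\cdot\nabla w-\nu\Delta w)\,dx\wedge dy .
\end{equation}

\subsubsection*{Inviscid waves}
By an \emph{inviscid wave of constant vorticity} $\gamma$ we mean a domain $\Omega_0$, with a real-analytic surface $S_0$ which is not horizontal, and a function $\psi_0$ such that
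\begin{equation}\label{eq:Euler}
\Delta\psi_0=\gamma\ \text{ in }\Omega_0,\qquad \psi_0=0\ \text{ on }B,\qquad \psi_0=m,\quad \tfrac12V^2+gy=Q\ \text{ on }S_0 .
\end{equation}
We require that neither $V$ nor the bed velocity $U:=\pa_y\psi_0|_B$ has a zero.

Let $\rho:=V^{-2}\pa_n(\frac12|\nabla\psi_0|^2+gy)$. The kernel of the linearisation of \eqref{eq:Euler} is
\[
\NN:=\{\phi\colon \Delta\phi=0\text{ in }\Omega_0,\ \phi=0\text{ on }B,\ \pa_n\phi=\rho\phi\text{ on }S_0\}.
\]
It has a finite basis $\phi_1,\dots,\phi_N$, with $\phi_1=\pa_x\psi_0$. Since $\phi_1=-Vy_s$ on $S_0$, we can complete $e_1:=y_s$ by smooth functions $e_2,\dots,e_N$ so that
\begin{equation}\label{eq:e}
\det\Big(\oint_{S_0}e_i\,\phi_l\,V^{-1}ds\Big)_{i,l}\ne0 .
\end{equation}
The wind pressure will be
\begin{equation}\label{eq:Pi}
\Pi=\beta_1y_s+\beta_2e_2+\dots+\beta_Ne_N ,
\end{equation}
where $y_s$ is taken on the unknown surface and $e_2,\dots,e_N$ are fixed functions of the coordinate $q$ introduced below. We call the wave \emph{regular} if $N=1$, or if $N=2$ and \eqref{eq:e} holds with $e_2=1$. A constant pressure can be absorbed in $H$, so for regular waves \eqref{eq:Pi} reduces to Jeffreys' law $\Pi=\beta_1y_s$.

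\subsubsection*{Streamline coordinates}
Let $\ve^B:=\sgn U$ and $\ve^S:=\frac1{2\pi}\oint_{S_0}V\,ds$. Choose a smooth orientation-preserving diffeomorphism $X_0(q,p)$ from $\s\times[0,1]$ onto $\overline\Omega_0$ as follows. Near $B$, let $q=x$ and $\psi_0=\ve^Bp$. Near $S_0$, let $\psi_0=m+\ve^S(p-1)$, and let $q$ be constant along the normals, with $dq=V\,ds/\ve^S$ on $S_0$. Then $X_0$ is conformal along $p=1$ and extends analytically across that line.

Write $d^B:=p$, $d^S:=1-p$ and $d:=\min(d^B,d^S)$. The superscript $j\in\{B,S\}$ is dropped when it is clear. Fix $d_0>0$ so small that the description above holds for $d\le7d_0$, and a cut-off function $\chi(p)$ equal to $1$ for $d\le5d_0$ and to $0$ for $d\ge6d_0$. A single function $\phi(q,p)$, vanishing at $p=0$, describes both the domain and the stream function through
\begin{equation}\label{eq:X}
X(q,p):=X_0(q,\,p-\chi\phi/\ve),\qquad \psi\circ X:=\psi_0\circ X_0+(1-\chi)\phi .
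\end{equation}
We assume that $\phi$ is uniformly small and that $(\chi\phi)_p/\ve<1$, so that $X$ is a diffeomorphism onto its image $\overline\Omega$. To first order, the change of $\psi$ at a fixed point of the plane is $\phi$.

For functions of $(q,p)$, the symbols $\nabla$ and $\dv$ refer to these variables. Let $J:=\det DX$ and $A:=J\,(DX^{T}DX)^{-1}$. Where $\chi=1$, the lines $p=\text{const}$ are streamlines of $\psi$, and
\begin{equation}\label{eq:Theta}
\Theta(w)=\nu(A\nabla w)_2\,dq+\big(\ve w-\nu(A\nabla w)_1\big)\,dp .
\end{equation}
Near the bed $X=(q,y(q,p))$, and
\begin{equation}\label{eq:bed}
\mathbf u=\frac{\ve}{y_p}(1,y_q),\qquad A_{11}=y_p,\qquad A_{12}=-y_q,\qquad A_{22}=\frac{1+y_q^2}{y_p}.
\end{equation}

\begin{lemma}\label{lemma:div}
One has $(\Delta\psi)\circ X=\dv F+F_0$, where $F=(F_1,F_2)$ and $F_0$ are smooth functions of $(q,p,\phi,\nabla\phi)$, analytic in $(\phi,\nabla\phi)$. The matrix $a:=\pa F/\pa(\nabla\phi)$ is symmetric and equals $A/J$ for $\phi=0$. Where $\chi=1$, it is positive definite and $F_2=|\mathbf u|^2/(2\ve)$.
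\end{lemma}

\begin{proof}
Let $\ell(q,p,\phi,\nabla\phi):=\frac12J|\mathbf u|^2$. By \eqref{eq:X}, a variation $\dot\phi$ changes $\psi$ at a fixed point of the plane by $K\dot\phi/J$, where
\[
K:=(1-\chi'\phi/\ve)\,\det DX_0(q,p-\chi\phi/\ve)
\]
does not depend on $\nabla\phi$. Varying the Dirichlet integral gives $K\Delta\psi=\dv\ell_{\nabla\phi}-\ell_\phi$, and we take $F:=\ell_{\nabla\phi}/K$. The linearisation of $(\Delta\psi)\circ X$ at $\phi=0$ is the Laplacian, so $a=A/J$ there. Where $\chi=1$ we have $J=K(1-\phi_p/\ve)$ and $\ell=\ve^2|X_q|^2/(2J)$, which gives $F_2$. Finally, $|X_q|^2$ is a quadratic polynomial in $\phi_q$ without real zeros, so the Hessian of $\ell$ in $\nabla\phi$ is positive definite.
\end{proof}

\subsubsection*{Boundary layers}
In both layers we use the variable $T=d^j/\delta\ge0$. A \emph{Prandtl layer} for $U$ is a smooth function $W$ on $\s\times[0,\infty)$, decaying exponentially with all its derivatives, such that $U^2+W>0$ and
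\begin{equation}\label{eq:Prandtl}
W_q=uW_{TT},\qquad u:=\sgn(U)\sqrt{U^2+W},\qquad u(q,0)=c_0
\end{equation}
for some constant $c_0$. It is \emph{non-degenerate} if the problem
\begin{equation}\label{eq:linPrandtl}
\dot W_q=u\dot W_{TT}+\frac{W_{TT}}{2u}\dot W,\qquad \dot W(q,0)=\text{const},
\end{equation}
has no non-zero exponentially decaying solution. Such layers are constructed in Proposition~\ref{prop:Prandtl}.

At the surface, let
\begin{equation}\label{eq:sigma0}
\sigma_0:=\gamma+2\,\frac{\oint_{S_0}\kappa V^2\,ds}{\oint_{S_0}V\,ds}.
\end{equation}
Then $\sigma_0-\gamma-2\kappa V$ has mean zero with respect to $q$. By Fourier series there is a unique exponentially decaying solution of
\begin{equation}\label{eq:heat}
\ve^SZ_q=Z_{TT},\qquad Z(q,0)=\sigma_0-\gamma-2\kappa V .
\end{equation}

\section{Functional-analytic framework}\label{sec:functional}

In Sections~\ref{sec:functional}--\ref{sec:existence} we fix an inviscid wave of constant vorticity and a non-degenerate Prandtl layer for it. The viscosity is small, and the positive constants $C$ and $c_*$ do not depend on it.

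\subsubsection*{The map $\FF$}
We first assume that $\omega=\gamma$ in the interior. The resulting error is removed in Section~\ref{sec:existence}. Near each boundary we write $\omega=\gamma+w^j$ and $H=Q+\gamma(\psi-m)+h^j$, and we let $w^j$ and $h^j$ be defined on the whole half-cylinder $d^j\ge0$. Using a fixed cut-off function, let $A^j$ be a convex combination of $A$ and $I$ which equals $A$ for $d^j\le4d_0$ and $I$ for $d^j\ge5d_0$. Let $\zeta^j(p)$ be a cut-off function equal to $1$ for $d^j\le3d_0$ and to $0$ for $d^j\ge4d_0$.

The unknown is $z=(\phi,w^B,h^B,w^S,h^S,c,\sigma,\beta)$, and $\FF(z)$ has the components
\begin{subequations}\label{eq:F}
\begin{align}
r^0&=\dv F+F_0-\gamma-\zeta^Bw^B-\zeta^Sw^S,\label{eq:Fa}\\
r^j&=\big(h^j_q-\nu(A^j\nabla w^j)_2,\ h^j_p-\ve^jw^j+\nu(A^j\nabla w^j)_1\big),\qquad j=B,S,\label{eq:Fb}\\
r_1&=[\psi_y-c]_{p=0},\label{eq:Fc}\\
r_2&=[\gamma+w^S+2\kappa V-\sigma]_{p=1},\label{eq:Fd}\\
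r_3&=[\tfrac12V^2+gy+\Pi-2\nu V_s-h^S-Q]_{p=1},\label{eq:Fe}\\
r_4&=\Big(\oint_{S_0}\phi\,\phi_i\,ds\Big)_{1\le i\le N}.\label{eq:Ff}
\end{align}
\end{subequations}
For $d^j\le4d_0$, the pair $r^j$ represents the one-form $dh^j-\Theta(w^j)$.

\subsubsection*{The spaces}
We expand in Fourier series in $q$. For $k\in\Z$ let
\[
\br k:=1+|k|,\qquad M_k:=\big(\br k^2+\br k/\nu\big)^{1/2},\qquad \alpha^B_k:=1,\qquad \alpha^S_k:=\br k/M_k .
\]
Here $1/M_k$ is the thickness of the layers at frequency $k$, and $\alpha_k^j$ is their strength. For a function on the half-line $d^j\ge0$, put
\[
|f|_{j,k}:=\sup e^{\vt d^j/\delta}|f|/\alpha^j_k .
\]
The number $\vt>0$ is fixed so that $W$, $Z$ and their derivatives are $O(e^{-3\vt T})$. It is also taken small in terms of $\ve^j$ and the ellipticity constants below, which do not depend on it.

For $C^1$ functions of $p$ with $\phi(0)=0$, the norm of $\XX_k$ is
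\[
\sup\big(\br k|\phi|+|\phi_p|\big)+\sum_j\Big(\frac{|w^j|_{j,k}}{M_k}+\frac{|w^j_p|_{j,k}}{M_k^2}+\frac{\br k|h^j|_{j,k}+|h^j_p-\ve^jw^j|_{j,k}}{\nu M_k^2}\Big).
\]
The norm of $\YY_k$ is
\[
\inf_{r^0=\pa_pG_1+G_0}\sup\Big(|G_1|+\frac{|G_0|}{\br k}\Big)+\sum_j\frac{|r^j|_{j,k}}{\nu M_k^2}+|r_1|+\frac{|r_2|}{\br k}+\frac{|r_3|}{1+\nu\br k},
\]
where $G_0$, $G_1$ and $r^j$ are continuous. The real Banach spaces $\XX$ and $\YY$ are defined by
\[
\|z\|:=\sup_k\br k^8\|\hat z_k\|_{\XX_k}+|c|+|\sigma|+|\beta|,\qquad
\|r\|:=\sup_k\br k^8\|\hat r_k\|_{\YY_k}+|r_4| ,
\]
where $\hat z_k$ and $\hat r_k$ are the Fourier coefficients of the components that are functions.

The approximate solution $z^a$ is given by $(c,\sigma,\beta)=(c_0,\sigma_0,0)$ and
\begin{equation}\label{eq:za}
\begin{gathered}
\phi^a=\delta\ve^B\zeta^B\int_0^{p/\delta}\Big(1-\frac Uu\Big)dT,\qquad
w^B=\frac{W_T}{2\ve^B\delta},\qquad h^B=\frac W2,\\
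w^S=Z,\qquad h^S=\delta\ve^S\int_T^\infty Z\,dT' .
\end{gathered}
\end{equation}
It is bounded in $\XX$. Note that $\phi^a=O(\delta)$, whereas $\phi^a_p$ is of order one near the bed. The factor $1-\phi^a_p/\ve^B$ is positive and bounded away from zero.

\begin{lemma}\label{lemma:F}
On a ball in $\XX$ with centre $z^a$ and radius independent of $\nu$, the map $\FF$ is analytic with values in $\YY$, and $\|D\FF\|+\|D^2\FF\|\le C$. Moreover, $\|\FF(z^a)\|\le C\delta$.
\end{lemma}

\begin{proof}
Let $v_k>0$ be non-decreasing in $|k|$, with $v_k/\br k^2$ non-increasing. Splitting the sum at $\br l=2\br k$ gives
\begin{equation}\label{eq:conv}
\sum_l\br{k-l}^{-8}\br l^{-8}v_l\le C\br k^{-8}v_k .
\end{equation}
Thus the functions with $\sup_k\br k^8\sup_p|\hat f_k|<\infty$ form a Banach algebra. By expansion in power series about $(\phi^a,\nabla\phi^a)$, the quantities $F$, $F_0$, $A^j$, $V$ and $\psi_y$ are analytic maps into this algebra, with uniform bounds. The products $\nu A^j\nabla w^j$, $\kappa V$ and $\nu V_s$ are controlled by \eqref{eq:conv} with $v_k=\nu\alpha_k^jM_k^2$, $\br k$ and $1+\nu\br k$, respectively.

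It remains to consider $\zeta w$ in \eqref{eq:Fa}. If $\nu\br k\ge1$, then $M_k\le2\br k$, and we regard $\zeta w$ as a term $G_0$. If $\nu\br k<1$, then $\nu M_k^2\le2\br k$, and we write
\begin{equation}\label{eq:source}
\ve\zeta w=\pa_p(\zeta h)-\zeta'h-\zeta(h_p-\ve w).
\end{equation}
In both cases the bound is uniform.

We now estimate $\FF(z^a)$. All bounds hold with any number of $q$-derivatives. Near the bed, \eqref{eq:X} and \eqref{eq:bed} give $\psi_y=u+O(p+\delta)$, $A_{22}=u/\ve+O(p+\delta)$ and $A_{12}=O(p+\delta)$. Hence $r^B=O(\delta e^{-2\vt T})$ by \eqref{eq:Prandtl}. Near the surface $A=I+O(d)$, so $r^S=O(\delta^2e^{-2\vt T})$ by \eqref{eq:heat}. This suffices, since $\nu\alpha^S_kM_k^2\ge\delta$. Further, $r_1=r_2=0$, $r_4=0$ and $r_3=O(\delta)$.

For $r^0$ we subtract the identity $\dv F+F_0=\gamma$, valid for $\phi=0$. By Lemma~\ref{lemma:div}, the change in $F_2$ is $\zeta^BW/(2\ve^B)+O(\delta)$, and the derivative of the first term cancels $\zeta^Bw^B$ up to an exponentially small error. All remaining terms are $O(\delta+e^{-\vt d/\delta})$, so their primitives in $p$ are $O(\delta)$.
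\end{proof}

\subsubsection*{Linearisation}
Let $\LL:=D\FF(z^a)$. From now until the end of Section~\ref{sec:linear}, $z$ denotes the argument of $\LL$, a dot denotes the linearisation of a quantity at $z^a$, and $a$ and $A^j$ are evaluated at $z^a$. These matrices are uniformly positive definite and have bounded $q$-derivatives of all orders. Their $p$-derivatives are $O(1/\delta)$, and $O(1)$ near the surface.

The principal parts of \eqref{eq:Fa}--\eqref{eq:Fe} are
\begin{equation}\label{eq:principal}
\begin{gathered}
\dv(a\nabla\phi)-\zeta^Bw^B-\zeta^Sw^S,\qquad \text{the expressions \eqref{eq:Fb}},\\
[b\phi_p]_{p=0},\qquad [w^S-2\lambda\phi_{qq}]_{p=1},\qquad [\lambda(\ve^S\phi_p-2\nu\phi_{pq})-h^S]_{p=1},
\end{gathered}
\end{equation}
where $b=c_0^2/|U|$ and $\lambda=(V/\ve^S)^2$. Indeed, on the surface $\pa_s=\sqrt\lambda\,\pa_q$, the normal displacement is $-\phi/V$, and $\dot V=V\phi_p/\ve^S+O(\phi)$. Conformality gives
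\begin{equation}\label{eq:conformal}
a=\lambda I,\qquad A^S=I\qquad\text{at }p=1 .
\end{equation}

Omit $c,\sigma,\beta$ and \eqref{eq:Ff}, and let $\LL(q,k):=e^{-ikq}\LL e^{ikq}$ act on functions of $p$. This is a quadratic polynomial in $k$. Each of its monomials is uniformly bounded from $\XX_k$ to $\YY_k$, together with all $q$-derivatives. Moreover, $\LL(q,k)$ differs by $O(1/\br k)$ from the operator obtained by freezing $q$ in \eqref{eq:principal} and replacing $\pa_q$ by $ik$. For the terms $\nu\dot A^j\nabla(w^j)^a$, this holds because $\nu\nabla(w^j)^a$ is $O(e^{-3\vt T})$ at the bed and $O(\delta e^{-3\vt T})$ at the surface. The other terms contain one derivative fewer than the norms allow.

\section{Uniform invertibility of the linearisation}\label{sec:linear}

We begin with a pointwise estimate for ordinary differential equations. Write $\nabla_k:=(ik,\pa_p)$.

\begin{lemma}\label{lemma:ODE}
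Let $P(p)$ be a bounded, uniformly positive definite, real symmetric matrix on $[0,1]$ or on a half-line. Let $k\in\Z\setminus\{0\}$, $\varkappa\in\R$ and $M:=(k^2+|\varkappa|)^{1/2}$. For bounded $G_0,G_1$, the equation
\[
\nabla_k\cdot(P\nabla_kv)-i\varkappa v=\pa_pG_1+G_0
\]
has a unique bounded solution with given values at the finite end points $e$, and
\[
M|v(p)|+|v_p(p)|\le C\sup_{p'}e^{-c_*M|p-p'|}\Big(|G_1|+\frac{|G_0|}M\Big)(p')+CM\sum_e e^{-c_*M|p-e|}|v(e)| .
\]
The constants depend only on the ellipticity constants of $P$.
\end{lemma}

\begin{proof}
Subtracting multiples of $e^{-M|p-e|}$, we may assume that $v(e)=0$. The form $\int P\nabla_kv\cdot\overline{\nabla_kv}+i\varkappa|v|^2$ has modulus at least $C^{-1}\int|v_p|^2+M^2|v|^2$. This persists under conjugation with $e^{-2c_*M|p-p_0|}$ when $c_*$ is small. We obtain existence, uniqueness and a weighted $H^1$ estimate centred at any point $p_0$. On an interval of length $1/M$ containing $p_0$, apply Sobolev's inequality to $v$ and to $(P\nabla_kv)_2-G_1$. The derivative of the latter is $G_0+i\varkappa v-ik(P\nabla_kv)_1$, and the estimate follows.
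\end{proof}

\begin{lemma}[High frequencies]\label{lemma:high}
There is $k_0$, independent of $\nu$, such that $\LL(q,k)\colon\XX_k\to\YY_k$ has a uniformly bounded inverse for $|k|\ge k_0$.
\end{lemma}

\begin{proof}
It suffices to treat the frozen principal part. Eliminating $h$ from \eqref{eq:Fb} gives
\[
\nabla_k\cdot(A^j\nabla_kw)-\frac{i\ve k}\nu w=\frac1\nu\big(ik\,(r^j)_2-\pa_p(r^j)_1\big).
\]
Lemma~\ref{lemma:ODE} applies with $M$ comparable to $M_k\ge\br k^{1/2}/\delta$. The weight $e^{\vt d/\delta}$ varies slowly on the scale $1/M$, so the lemma bounds $w^j$ in the norm of $\XX_k$. Then \eqref{eq:Fb} gives $h^j$, and the lemma with $\varkappa=0$ gives $\phi$. Consequently, the interior equations and the three numbers
\[
x_0:=w^B(0)/M_k,\qquad x_1:=|k|\phi(1),\qquad x_2:=w^S(1)/(\lambda|k|)
\]
define an isomorphism on $\XX_k$, with uniform bounds. It remains to invert the $3\times3$ matrix which maps $(x_0,x_1,x_2)$ to the normalised boundary expressions when $r^0=0$ and $r^j=0$. By Lemma~\ref{lemma:ODE}, the entries that couple the bed to the surface are $O(e^{-c_*|k|})$.

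To compute the other entries, take any sequence of triples $(q,k,\nu)$ with $|k|\to\infty$, and rescale the distance to the boundary by $M_k$. Since $M_k\delta\to\infty$, the coefficients converge to constants along a subsequence. By Lemma~\ref{lemma:ODE}, normalised homogeneous solutions converge locally in $C^1$.

\emph{The bed.} Let $x=(1,0,0)$. Let $v$ solve $\nabla_k\cdot(a\nabla_kv)=0$ with $v(0)=1$ and $v(1)=0$. Green's formula gives
\[
a_{22}\phi_p(0)=-\int_0^1\zeta^Bw^B\,\bar v\,dp .
\]
In the variable $t=M_kp$, the function $w^B/M_k$ is bounded by $Ce^{-c_*t}$ and tends to $e^{-\mu_1t}$, where $\operatorname{Re}\mu_1>0$. The bounded function $v$ tends to $e^{-\mu_2t}$, where $\operatorname{Re}\mu_2\ge0$. (If $k/M_k\to0$, then $\mu_2=0$, because $|v_p|\le C|k|$.) The integral therefore tends to $1/(\mu_1+\bar\mu_2)\neq0$.

\emph{The surface.} Let $\mu^2:=k^2+i\ve^Sk/\nu$ with $\operatorname{Re}\mu>0$, and let $\varrho:=\mu/|k|$. By \eqref{eq:conformal}, the same argument gives $w_p^S(1)=(1+o(1))\mu w^S(1)$ and
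\[
\phi_p(1)=x_1+\frac{x_2}{\varrho+1}+o(|x|),
\]
where the coefficient of $x_1$ is found by rescaling with $|k|$. Also $h^S(1)=\nu w^S_p(1)/(ik)$. Divide the two surface expressions in \eqref{eq:principal} by $\lambda|k|$ and by
\[
\lambda(\ve^S-2i\nu k)=\lambda\nu(\mu^2+k^2)/(ik),
\]
respectively. The moduli of these factors are comparable to the weights in $\YY_k$. Up to $o(|x|)$, the results are
\[
2x_1+x_2\qquad\text{and}\qquad x_1+\Big(\frac1{\varrho+1}-\frac\varrho{\varrho^2+1}\Big)x_2 .
\]
Up to sign, the determinant is
\begin{equation}\label{eq:det}
\frac{\varrho-1}{\varrho+1}+\frac{2}{\varrho+1/\varrho},
\end{equation}
a form of the classical dispersion function for viscous surface waves \cite{Lamb}. We have $\operatorname{Re}\varrho^2=1$ and $\operatorname{Re}\varrho>0$, so $|\varrho|\ge1$. Hence the first term has non-negative real part and the second has positive real part. Since \eqref{eq:det} tends to $1$ as $\varrho\to\infty$, it is bounded away from zero.
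\end{proof}

\begin{lemma}\label{lemma:Fredholm}
There is $k_1$, independent of $\nu$, such that
\begin{equation}\label{eq:high}
\|z\|\le C\Big(\|\LL z\|+\max_{|k|\le k_1}\|\hat z_k\|_{\XX_k}+|c|+|\sigma|+|\beta|\Big).
\end{equation}
Moreover, $\LL\colon\XX\to\YY$ is a Fredholm operator of index zero.
\end{lemma}

\begin{proof}
For \eqref{eq:high} we may assume that $(c,\sigma,\beta)=0$. Let $\LL_l(k)$ and $\mathcal R_l(k)$ be the Fourier coefficients in $q$ of $\LL(q,k)$ and of its inverse. They decay faster than any power of $l$, uniformly in $\nu$ and $|k|\ge k_0$. Since $\LL(q,k)^{-1}\LL(q,k)=I$,
\[
\hat z_k=\sum_l\mathcal R_l(k)\,\widehat{(\LL z)}_{k-l}+\sum_{l,l'}\mathcal R_l(k)\big(\LL_{l'}(k)-\LL_{l'}(k-l-l')\big)\hat z_{k-l-l'} .
\]
Changing $k$ to $k-l$ changes the norms of $\XX_k$ and $\YY_k$ by a factor of at most $C\br l^2$. The difference in the last sum gains a factor $C\br{l+l'}^2/\br k$, because $\LL(q,k)$ is a polynomial in $k$ with bounded monomials. Thus
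\[
\br k^8\|\hat z_k\|_{\XX_k}\le C\|\LL z\|+C\br k^{-1}\|z\|,
\]
which implies \eqref{eq:high}.

Now fix $\nu$. Let $\LL^\flat$ be given by \eqref{eq:principal} with $a=A^j=I$ and $b=\lambda=1$, and with last component zero. The proofs of Lemma~\ref{lemma:high} and \eqref{eq:high} apply to all the operators $\LL^t:=(1-t)\LL+t\LL^\flat$, $0\le t\le1$.

Take a bounded sequence in $\XX$ on which $\LL^t$ tends to zero. After passing to a subsequence, the parameters converge, and $\phi$, $w^j$ and $h^j$ converge locally uniformly together with their first $q$-derivatives. The equations then give the same convergence for $\phi_p$, $w^j_p$ and $h^j_p$. For $d^j\ge5d_0$, the system \eqref{eq:Fb} has constant coefficients. Its exponents have real parts $0$ for $k=0$, and of modulus greater than $\vt/\delta$ for $k\ne0$. Hence each Fourier coefficient converges in $\XX_k$, and by \eqref{eq:high} the subsequence converges in $\XX$. It follows that $\LL^t$ is semi-Fredholm, and its index does not depend on $t$.

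The operator $\LL^\flat$ acts on each mode separately, and is uniformly invertible on the high modes. On each mode the interior equations are onto. For $k\ne0$ they leave three free constants for three boundary conditions. For $k=0$ they leave one. With the $N+2$ parameters and the $N$ conditions \eqref{eq:Ff}, the index is zero.
\end{proof}

\begin{proposition}\label{prop:inverse}
For small $\nu$ the operator $\LL$ is invertible, and $\|\LL^{-1}\|\le C$.
\end{proposition}

\begin{proof}
Otherwise, by Lemma~\ref{lemma:Fredholm}, there is a sequence $\nu\to0$ along which $\|z\|=1$ and $\LL z\to0$. By \eqref{eq:high}, we obtain a contradiction if the parameters and each $\|\hat z_k\|_{\XX_k}$ tend to zero. We pass to subsequences without comment.

In the layers, use the variable $T$ and put
\[
(\tilde w^B,\tilde h^B):=(\delta w^B,h^B),\qquad (\tilde w^S,\tilde h^S):=(w^S,-h^S/\delta).
\]
The Fourier coefficients of $\tilde w$, $\tilde w_T$ and $\tilde h$ are $O(\br k^{-6}e^{-\vt T})$, and those of $\nabla\phi$ are $O(\br k^{-8})$. Therefore convergence of each mode implies convergence with four $q$-derivatives. In both layers,
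\begin{equation}\label{eq:scaled}
\begin{aligned}
\tilde h_T&=\ve\tilde w+O(\delta e^{-\vt T}),\\
\tilde h_q&=A^j_{22}\tilde w_T+O\big((|\phi|+|\nabla\phi|)e^{-3\vt T}\big)+o(e^{-\vt T}).
\end{aligned}
\end{equation}
Furthermore, by \eqref{eq:Fa} and \eqref{eq:source}, the function
\[
E:=\dot F_2-\zeta^Bh^B/\ve^B-\zeta^Sh^S/\ve^S
\]
is the sum of a uniformly Lipschitz function and one that tends to zero uniformly. Thus $E$ and $\phi$ converge uniformly on $\s\times[0,1]$. Recall that $\dot F_2=a_{22}\phi_p+a_{21}\phi_q+O(\phi)$.

\emph{The outer flow.} Since $h^S=O(\delta)$, the functions $\phi$ converge in $C^1$ away from the bed. The limit $\phi_*$ is harmonic in $\Omega_0$ and vanishes on $B$. By \eqref{eq:Fe},
\[
V(\pa_n\phi_*-\rho\phi_*)+\sum_i(\lim\beta_i)\,e_i=0\qquad\text{on }S_0 .
\]
Green's formula with $\phi_1,\dots,\phi_N$, together with \eqref{eq:e}, shows that $\beta\to0$. Then $\phi_*\in\NN$, and $\phi_*=0$ by \eqref{eq:Ff}. The limit of $E$ is continuous and vanishes for $p>0$, so $E\to0$ uniformly, also at the bed.

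\emph{The layer at the bed.} The functions $2\tilde h^B$ converge locally uniformly to a function $\dot W=O(e^{-\vt T})$. Let $\dot u$ be the linearisation of $\psi_y$. For bounded $T$ we have $\ve\dot F_2=u\dot u+o(1)$ by Lemma~\ref{lemma:div}, and $\ve\dot A_{22}=\dot u+o(1)$ by \eqref{eq:bed}. Hence $E\to0$ means that $\dot u\to\dot W/(2u)$. The limits of the linearised equations \eqref{eq:Fb} and \eqref{eq:Fc} are then exactly \eqref{eq:linPrandtl}, with the constant $2c_0\lim c$. By non-degeneracy, $\dot W=0$ and $c\to0$. It follows that $\phi_p$, $\tilde w^B$ and $\tilde w^B_T$ tend to zero for bounded $T$. Since $h^B=O(e^{-\vt T})$, we conclude that $\nabla\phi\to0$ uniformly on $\s\times[0,1]$.

\emph{The layer at the surface.} By \eqref{eq:scaled} and \eqref{eq:Fd}, the limit of $\tilde w^S$ is a decaying solution of $\ve w_q=w_{TT}$ with the constant boundary value $\lim\sigma$. Its mean is affine in $T$ and so vanishes. Thus $\sigma\to0$, and the other modes vanish as well. Hence $\tilde w^S$, $\tilde h^S$ and $\tilde w^S_T$ tend to zero for bounded $T$.

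\emph{The tails.} Let $T_\nu\to\infty$, and consider $e^{\vt T_\nu}(\tilde w,\tilde h)(q,T_\nu+T)$ in either layer. By \eqref{eq:scaled}, these functions converge locally in $C^1$ to a solution of
\[
h_T=\ve w,\qquad h_q=A_*(q)w_T\qquad\text{on }\s\times\R,
\]
with $C^{-1}\le A_*\le C$ and $|h|\le Ce^{-\vt T}$. A change of the variable $q$ makes $A_*$ constant. The mean of $h$ is then affine in $T$, and its other modes are combinations of exponentials whose rates exceed $\vt$ in modulus. The bound on the whole line forces $h=0$.

Thus $e^{\vt T}(\tilde w,\tilde w_T,\tilde h)\to0$ uniformly in both layers. The second equation in \eqref{eq:Fb} now shows that the term $h_p-\ve w$ in the norm of $\XX_k$ tends to zero too.
\end{proof}

\section{Existence of viscous waves and the inviscid limit}\label{sec:existence}

\begin{theorem}[Existence]\label{thm:main}
Let $(\Omega_0,\psi_0)$ be an inviscid wave of constant vorticity $\gamma$, with velocity $\mathbf u_0$, whose bed velocity $U$ has a non-degenerate Prandtl layer. Then for every sufficiently small $\nu>0$ there is a solution of \eqref{eq:NS}, with the wind pressure \eqref{eq:Pi}, such that
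\[
|\beta|+|c-c_0|+|\sigma-\sigma_0|\le C\sqrt\nu .
\]
Its surface is within $C\sqrt\nu$ of $S_0$ in $C^4$. There is a diffeomorphism $X\colon\s\times[0,1]\to\overline\Omega$ with $|X-X_0|\le C\sqrt\nu$ and
\begin{equation}\label{eq:expansion}
\Big|\,\mathbf u\circ X-\mathbf u_0\circ X_0-\big(u(q,p/\sqrt\nu)-U(q),\,0\big)\Big|\le C\sqrt\nu .
\end{equation}
On each compact subset of $\Omega_0$ one has $|\omega-\gamma|\le Ce^{-c_*/\sqrt\nu}$, with constants depending on the subset. If the wave is regular, one may take $\Pi=\beta_1y_s$.
\end{theorem}

\begin{proof}
We first solve \eqref{eq:F} with small right-hand sides. We then choose these so that the two layers join to a solution of \eqref{eq:NSa} in the whole fluid.

\subsection*{Part I. The layers}
By Lemma~\ref{lemma:F} and Proposition~\ref{prop:inverse}, the map $z\mapsto z-\LL^{-1}(\FF(z)-r)$ is a contraction of a ball $\|z-z^a\|\le C\delta$ whenever $\|r\|\le\delta$. Its fixed point $z(r)$ depends continuously on $r$.

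Let $\mathcal K$ be the set of $r=(r^0,r^B,r^S,0,0,0,0)$ such that $r^0$ is supported in $d\ge d_0$, each $r^j$ is supported in $d_0\le d^j\le2d_0$, and
\[
\|r\|_{C^8}\le e^{-5\vt d_0/(2\delta)} .
\]
For small $\nu$ these satisfy $\|r\|\le\delta$, because the weight in $\YY_k$ is at most $e^{2\vt d_0/\delta}$ on the support of $r^j$.

Let $r\in\mathcal K$ and $z=z(r)$. In the region $d\ge d_0/4$, the function $\phi$ is small in $C^1$ and solves a uniformly elliptic equation with a bounded right-hand side. The functions $w^j$ solve
\[
\nu\dv(A^j\nabla w^j)-\ve^jw^j_q=\pa_q(r^j)_2-\pa_p(r^j)_1 .
\]
Apply interior regularity to the two equations in turn, using balls whose radii are powers of $\nu$. For $d\ge d_0/2$, this bounds $\phi$ in $C^{9,1/2}$ by $\nu^{-C}$. For $3d_0\le d^j\le4d_0$, it bounds $w^j$ and $h^j$ in $C^{8,1/2}$ by $\nu^{-C}e^{-3\vt d_0/\delta}$.

Regard $r^j$ as a one-form, and put
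\[
R:=\sum_j\big(\Theta(\zeta^jw^j)-d(\zeta^jh^j)+r^j\big)=\sum_j\big(\nu w^j(\zeta^j_y\,dx-\zeta^j_x\,dy)-h^j\,d\zeta^j\big).
\]
This form is supported in $3d_0\le d\le4d_0$, and $\|R\|_{C^{8,1/2}}\le\nu^{-C}e^{-3\vt d_0/\delta}$.

\subsection*{Part II. The interior}
The region $D:=X(\{d\ge d_0/2\})$ is bounded by two streamlines, and contains all stagnation points. In it we solve
\[
d\Theta(w^0)=-dR\ \text{ in }D,\qquad \pa_nw^0=0\ \text{ on }\pa D .
\]
By \eqref{eq:dTheta}, this is a Neumann problem for $\mathbf u\cdot\nabla-\nu\Delta$. As $\mathbf u$ is divergence free and tangent to $\pa D$, the kernel and the cokernel consist of the constants. Since $\int_DdR=0$, there is a unique solution of mean zero, and
\[
\nu\|dw^0\|_{L^2}\le\|R\|_{L^2}.
\]
The form $\Theta(w^0)+R$ is closed, and it vanishes along $\pa D$. It therefore equals $dh^0$ for a periodic function $h^0$ of mean zero. By Schauder estimates, $w^0$ and $h^0$ are bounded in $C^{9,1/2}$ by $\nu^{-C}e^{-3\vt d_0/\delta}$.

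Let $\xi(p)$ be a cut-off function equal to $0$ for $d\le d_0$ and to $1$ for $d\ge2d_0$. Define $\tilde r$ by
\[
\tilde r^0:=\xi w^0,\qquad \tilde r^B+\tilde r^S:=\Theta(\xi w^0)-d(\xi h^0)+R .
\]
The last form is supported in $d_0\le d\le2d_0$, and $\tilde r^j$ denotes its part near the boundary $j$. We have
\[
\|\tilde r\|_{C^{8,1/2}}\le\nu^{-C}e^{-3\vt d_0/\delta}.
\]
Hence, for small $\nu$, the map $r\mapsto\tilde r$ sends $\mathcal K$ into a subset of $\mathcal K$ which is compact in $C^8$. It is continuous, by this compactness and the uniqueness in each step. Schauder's theorem gives a fixed point. For it, put
\[
\omega:=\gamma+\sum_j\zeta^jw^j+\xi w^0,\qquad H:=Q+\gamma(\psi-m)+\sum_j\zeta^jh^j+\xi h^0 .
\]
Then $\Delta\psi=\omega$ by \eqref{eq:Fa}, and
\[
dH-\Theta(\omega)=\Big(\sum_jr^j-R\Big)+\Big(R-\sum_j\tilde r^j\Big)=0 .
\]
The boundary conditions follow from \eqref{eq:X} and \eqref{eq:Fc}--\eqref{eq:Fe}. Solving \eqref{eq:Fa} for $\phi_{pp}$ shows that $\phi\in C^3$, so the solution is classical.

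The stated estimates follow from $\|z-z^a\|\le C\delta$, the formulas \eqref{eq:za}, and the exponential bounds on $w^B$, $w^S$ and $w^0$.
\end{proof}

\section{The structure of the set of inviscid limits}\label{sec:structure}

\subsection{Necessary conditions}
We now show that constant vorticity and the value \eqref{eq:sigma0} are forced. For a function $v(q,p)$, let $v^\sharp$ be $v$ minus its mean with respect to $q$.

\begin{lemma}\label{lemma:Cacc}
Let $\ve\ne0$, and let $A$ be bounded, measurable and uniformly positive definite on $\s\times(p_0,p_1)$. Suppose that $v\in H^1$ and $f\in L^2$ satisfy
\[
\ve v_q=\nu\dv(A\nabla v+f),\qquad \oint(A\nabla v+f)_2\,dq=0 .
\]
Let $\xi(p)$ be Lipschitz, and suppose that $\xi=0$ or $v^\sharp=0$ at each end point. Then, for $\nu\le1$,
\[
\iint\xi^2\big(\nu^{-1}|v^\sharp|^2+|\nabla v|^2\big)\le C\iint\big(|\xi'v^\sharp|^2+\xi^2|f|^2\big).
\]
\end{lemma}

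\begin{proof}
Test the equation with $\xi^2v$. The flux has mean zero, so $v$ may be replaced by $v^\sharp$ in the boundary terms and in the term containing $\xi'$. In $L^2$ norms, this gives
\[
\|\xi\nabla v\|\le C\|\xi'v^\sharp\|+C\|\xi f\| .
\]
Next, test with $\xi^2\pa_q^{-1}v^\sharp$. By Poincar\'e's inequality in $q$,
\[
\|\xi v^\sharp\|^2\le C\nu\big(\|\xi\nabla v\|+\|\xi f\|\big)\big(\|\xi\nabla v\|+\|\xi'v^\sharp\|\big).\qedhere
\]
\end{proof}

\begin{theorem}[Selection]\label{thm:selection}
Let $\nu\to0$ along a sequence.
\begin{enumerate}
\item[(i)] Let $\psi_\nu$ solve \eqref{eq:NSa} in an open subset of $\s\times\R$, and suppose that $\psi_\nu\to\psi$ in $C^1$. Let $D$ be a region with compact closure in that set, bounded by two level curves of $\psi$ which wind around the cylinder and on which $\nabla\psi\neq0$. Then $\Delta\psi$ is constant in $D$. In fact, $|\nabla\omega_\nu|\le Ce^{-c_*/\sqrt\nu}$ on each compact subset of $D$.
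\item[(ii)] Suppose that viscous waves converge to an inviscid wave of constant vorticity: the surfaces in $C^3$, the functions $V$ in $C^1$, and the velocities uniformly outside each neighbourhood of the bed. Then $\sigma\to\sigma_0$. If the limit is irrotational, then $\sigma_0\ne0$.
\end{enumerate}
\end{theorem}

\begin{proof}
(i) The velocities are bounded. Interior regularity on balls of radius $\nu$ therefore gives $|\nabla^l\omega_\nu|\le C_l\nu^{-1-l}$ on compact sets.

In a thin band next to either boundary curve, take $p=\psi_\nu$ and a fixed smooth angular coordinate $q$. These coordinates are uniformly bi-Lipschitz. By \eqref{eq:Theta} and the periodicity of $H$, Lemma~\ref{lemma:Cacc} applies with $v=\omega_\nu$ and $f=0$. Take $\xi=e^{\vt t/\delta}-1$, where $t$ is the distance from $p$ to the ends of the band. Since $\xi'^2\le2\vt^2\nu^{-1}(\xi^2+1)$, we obtain for small $\vt$ that
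\[
\iint\xi^2|\nabla\omega_\nu|^2\le C\nu^{-3}.
\]
Hence the middle third of each band contains a streamline of $\psi_\nu$ on which $\oint|\nabla\omega_\nu|^2\le Ce^{-c_*/\delta}$.

Multiply $\mathbf u\cdot\nabla\omega_\nu=\nu\Delta\omega_\nu$ by $\omega_\nu$, and integrate between these two streamlines. On each of them $\oint\pa_n\omega_\nu\,ds=0$. Therefore
\[
\iint|\nabla\omega_\nu|^2=\sum\oint\omega_\nu^\sharp\,\pa_n\omega_\nu\,ds\le Ce^{-c_*/\delta}.
\]
Interpolation with the polynomial bounds gives the pointwise estimate. The bands can be taken arbitrarily thin.

(ii) Near the viscous surface, choose coordinates as for $X_0$, but using $\psi_\nu$ and its own surface. Then $A\to I$ uniformly as $(d,\nu)\to0$, where $d=1-p$. By \eqref{eq:NSc}, the surface values of $\omega_\nu^\sharp$ are bounded in $C^1$. Let $Z_\nu(q,T)$ be the decaying solution of $\ve Z_q=Z_{TT}$ with these boundary values.

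The function $v:=\omega_\nu-Z_\nu(q,d/\delta)$ is constant on the surface. It satisfies the equations in Lemma~\ref{lemma:Cacc} with $f=A\nabla Z_\nu-(0,\pa_pZ_\nu)$, and
\[
\iint e^{2\vt d/\delta}|f|^2=o(1/\delta)
\]
for small $\vt$. Take $\xi=e^{\vt\min(d,2d_0-d)/\delta}$ for $d\le2d_0$, and let $\xi$ decrease linearly to zero at $d=3d_0$. The term with $\xi'$ is absorbed for $d\le2d_0$, and is exponentially small elsewhere by (i). The Cauchy--Schwarz inequality now gives $\iint_{d\le d_0}|\nabla v|\to0$. So the mean of $\omega_\nu=\sigma-2\kappa V$ on the surface, with respect to $V\,ds$, tends to $\gamma$. This says that $\sigma\to\sigma_0$.

If $\gamma=0$, then $\pa_n(\frac12|\nabla\psi_0|^2)$ equals $\kappa V^2$ on $S_0$ and vanishes on $B$. Hence $\oint\kappa V^2ds=\iint|D^2\psi_0|^2\,dx\,dy>0$.
\end{proof}

In the waves of \cite{EEW,EW} one has $\Delta\psi=\alpha\psi$ with $\alpha\neq0$, and $\nabla\psi\ne0$ on the surface. Part (i), applied to two streamlines near the surface, shows that they are not $C^1_{\rm loc}$ limits of viscous waves, whatever stresses act on the boundary.

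For a small wave of amplitude $a_0$ on a stream of speed $c$ and depth $d_*$, inserting the linear wave in \eqref{eq:sigma0} turns $\sigma_0=0$ into $\gamma\approx-2ca_0^2\coth d_*$. This is the mean vorticity predicted in \cite{LH53}.

\subsection{Existence of Prandtl layers}
We call a continuous curve \emph{locally analytic} if it has an injective real-analytic reparametrisation near each parameter value.

\begin{proposition}\label{prop:Prandtl}
Let all bed velocities below be smooth.
\begin{enumerate}
\item[(i)] There is an absolute constant $\ve_0>0$ such that $U$ has a non-degenerate Prandtl layer whenever $\|U-\bar U\|_{C^2}\le\ve_0|\bar U|$, where $\bar U\neq0$ is the mean of $U$.
\item[(ii)] Let $U_\tau$, $0\le\tau<\tau_1$, be a locally analytic curve in $C^2(\s)$, with $U_0$ constant and
\begin{equation}\label{eq:root2}
\max|U_\tau|<\sqrt2\,\min|U_\tau| .
\end{equation}
Then $U_\tau$ has a non-degenerate Prandtl layer for all $\tau$ outside a discrete subset of $[0,\tau_1)$.
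\end{enumerate}
\end{proposition}

\begin{proof}
By reflection we may assume that $U>0$. We seek zeros of the analytic map
\[
(W,c_0^2)\mapsto\big(W_q-uW_{TT},\ W|_{T=0}+U^2-c_0^2\big)
\]
in parabolic H\"older spaces with the weight $e^{\vt T}$, for small $\vt$. At $W=0$, a change of the variable $q$ turns the derivative into the heat operator with a free constant in the boundary data. This is an isomorphism. The implicit function theorem and scaling give (i).

At any other zero, the derivative is joined to the one at $W=0$ by uniformly parabolic operators with the same limit at $T=\infty$. By Schauder estimates it is a Fredholm operator of index zero. Its kernel does not depend on the small weight, because the coefficients converge exponentially. Thus it is invertible exactly when the layer is non-degenerate.

By the maximum principle, $W$ lies between the extreme values of $c_0^2-U^2$. So does its limit $0$. Hence $\min U^2\le c_0^2\le\max U^2$, and
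\[
u^2\ge U^2+c_0^2-\max U^2\ge2\min U^2-\max U^2>0
\]
under \eqref{eq:root2}. The equation is therefore uniformly parabolic, and the Krylov--Safonov and Schauder estimates give uniform local bounds. By periodicity in $q$ and Harnack's inequality, the oscillation of $W$ over $\{T\ge T_0+1\}$ is at most a fixed fraction of its oscillation over $\{T\ge T_0\}$. This gives uniform exponential decay. Consequently, over a compact $\tau$-interval and for small $\vt$, the set of zeros is compact. For $\tau=0$ the only zero has $W=0$, and it is non-degenerate.

Near any zero, a Lyapunov--Schmidt reduction gives $l$ real-analytic equations in $l$ unknowns and the local parameter of the curve. As in analytic bifurcation theory \cite{BT}, the closure of the set of non-degenerate zeros is locally empty or a real-analytic curve germ. Such a germ has an even number of half-branches, and on each of them $\tau$ is strictly monotone. By compactness, the number of non-degenerate zeros is therefore constant on either side of any given value of $\tau$, close to that value, and has the same parity on both sides. It equals one near $\tau=0$, so it is odd outside a discrete set.
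\end{proof}

Part (i) already covers waves of any shape in deep enough water. Suppose that $S_0$ lies above the level $y=d_*\ge1$. The vertical velocity is harmonic, vanishes on $B$ and is bounded by $\max|V|$. Hence $\|U-\bar U\|_{C^2}\le Ce^{-d_*}\max|V|$ with an absolute constant, and Theorem~\ref{thm:main} applies as soon as $e^{-d_*}\max|V|/|\bar U|$ is below an absolute threshold. Part (i) also covers the small waves with a critical layer constructed in \cite{Wahlen}, when the underlying stream is not stagnant at the bed.

Part (ii) applies to the curves of Constantin, Strauss and V\u{a}rv\u{a}ruc\u{a} \cite{CSV}. For every $\gamma$ and every conformal depth, they construct global, locally analytic curves of solutions of \eqref{eq:Euler} in conformal variables, which start at laminar flows and have $V\neq0$. Follow such a curve for as long as the surface is a simple curve above the bed and \eqref{eq:root2} holds. Then Theorem~\ref{thm:main} applies to every non-flat wave on it, outside a discrete set of parameter values.

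\begin{example}[Stokes waves]
Let $\gamma=0$, and let the conformal depth $d_*$ be at least $4$, which is less than two thirds of the wavelength. The profiles are graphs \cite{Varvaruca}. Their inclination $\theta=\sum\theta_l\sin lt$, as a function of the conformal variable $t$, therefore satisfies $|\theta|\le\pi/2$, and $|\theta_l|\le2$. The inclination of the flow vanishes on the bed and is conjugate to the logarithm of the speed. Hence
\[
\log\frac{\max|U|}{\min|U|}\le\sum_{l\ge1}\frac4{\sinh(ld_*)}<0.16<\log\sqrt2 ,
\]
and \eqref{eq:root2} holds along the entire curve.

Next we check regularity. A wave is regular exactly when the harmonic functions with $\phi=0$ on $B$ and $V(\pa_n\phi-\rho\phi)$ constant on $S_0$ form a space of dimension two. This dimension is never smaller than two. At the bifurcation point, the dispersion relation $m^2=gd_*^2\tanh d_*$ is crossed transversally as the depth varies with $m$ fixed, and $Q=m^2/(2d_*^2)+gd_*$ has a positive derivative there. The bifurcation is thus from a simple eigenvalue with $Q$ as parameter. So for small waves the space is spanned by $\pa_x\psi_0$ and the tangent to the branch. Along a locally analytic curve of Fredholm operators, the dimension of the kernel is minimal outside a discrete set.

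It follows that all Stokes waves on the global curve, however steep, are limits of viscous waves, with the exception of a discrete set. The viscous waves travel over a no-slip bed and are driven only by the pressure $\beta_1y_s$, with $\beta_1=O(\sqrt\nu)$, and the constant shear stress $\nu\sigma_0+O(\nu^{3/2})$. By Theorem~\ref{thm:selection}(ii), the shear stress cannot be omitted.
\end{example}

\end{document}
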